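\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand\qfor{\quad\text{for }}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\rad}{rad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Critical values and wandering domains]{On the number of critical values needed for a wandering domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 30D05, 37F10}

\begin{abstract}
A meromorphic function with finitely many singular values has no wandering domains. We study how far this theorem extends to functions with infinitely many. For a class of meromorphic functions with simple, well separated critical points, the deciding quantity is the series $\sum 2^{-k}\log r_k$, where $r_k$ is the radius at which the $k$th distinct critical value appears. If the series diverges, and the function has finitely many poles and is large on suitable loops, then every wandering domain is a Baker wandering domain. This leads to infinite-dimensional quasiconformal equivalence classes of entire functions in which no function has a wandering domain. When the critical values are bounded, and under a derivative bound, we show that the series converges if and only if the critical values can be moved so as to produce a wandering domain with totally disconnected limit set.
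\end{abstract}

\maketitle

\section{Introduction}
Let $f:\C\to\hat{\C}$ be a transcendental meromorphic function, with iterates $f^n$, Fatou set $F(f)$ and Julia set $J(f)$; see [\ref{wB93}] for the basic theory. If $U$ is a component of $F(f)$, then $U_n$ denotes the component which contains $f^n(U)$, and $U$ is a {\it wandering domain} if the $U_n$ are all different. In that case every limit function of $(f^n)$ in $U$ is a constant in $J(f)$, possibly $\infty$. These constants form a compact subset of $\hat{\C}$, the {\it limit set} $L(U)$. A wandering domain is a {\it Baker wandering domain} if $U_n\to\infty$ and, for large $n$, the component $U_n$ is bounded and surrounds~$0$. The first example is due to Baker [\ref{iB76}].

Rippon and Stallard [\ref{RS08}] studied the class $M_F$ of transcendental meromorphic functions with at most finitely many poles. They showed that a multiply connected wandering domain of such a function is a Baker wandering domain if its orbit contains no singular value, that is, no critical value or finite asymptotic value. Here we ask how many singular values a function needs in order to have a wandering domain of any other kind.

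Infinitely many are certainly needed. This is Sullivan's theorem [\ref{dS85}], as extended to entire functions by Eremenko and Lyubich [\ref{EL92}] and by Goldberg and Keen [\ref{GK86}], and to meromorphic functions by Baker, Kotus and L\"u [\ref{BKL}]. The theorem makes no assumption about the dynamics of $f$. It therefore holds at once for all functions which are {\it quasiconformally equivalent} to $f$, that is, for all meromorphic functions $\phi\circ f\circ\psi^{-1}$ with $\phi,\psi:\C\to\C$ quasiconformal.

For functions with infinitely many singular values, the known results apply to special families [\ref{wB93}, Section~4.6] or make assumptions about the dynamics of the singular values; see, for example, [\ref{BHKMT}] and [\ref{MR13}]. Recently Ye [\ref{Ye1}] proved that an entire function has no wandering domains if its singular set is compact and accumulates only in the Fatou set. In the other direction, Bishop [\ref{cB15}] constructed an entire function with a bounded singular set and a wandering domain, and further examples were given in [\ref{FJL}] and [\ref{MS20}].

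Our aim is to locate the boundary between these two types of result. We write $D(a,r)$ for an open disc, and put
\[
\la z\ra=1+|z|\quad\text{and}\quad \Delta(a,\eps)=D(a,\eps\la a\ra).
\]
If $z$ is not a pole, then the {\it cell} $V(z,\eps)$ is the component of $f^{-1}(\Delta(f(z),\eps))$ which contains~$z$. By a critical point we always mean a zero of $f'$. We denote by $\cR$ the class of transcendental meromorphic functions for which there exist $\eps_0\in(0,1/10]$, $\alpha\in(0,1]$ and $A>0$ such that, whenever $z$ is not a pole,
\begin{itemize}
\item[(R1)] $\diam V(z,\eps_0)\le A\la z\ra^{1-\alpha}$;
\item[(R2)] $V(z,\eps_0)$ contains at most one critical point, counted with multiplicity.
\end{itemize}
For example, $\cos z$ and the Weierstrass $\wp$-functions belong to $\cR$. Functions in $\cR$ have no finite asymptotic values.

Let $\nu(r)$ be the number of {\it distinct} values $f(c)$, where $c$ is a critical point with $|c|\le r$ and $|f(c)|\le r$. Put $r_k=\inf\{r\ge e:\nu(r)\ge k\}$, where $\inf\emptyset=\infty$, and
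\begin{equation}\label{B}
B(f)=\sum_{k=1}^\infty \frac{\log r_k}{2^k}=1+\int_e^\infty 2^{-\nu(r)}\,\frac{dr}{r}.
\end{equation}
This series resembles the Brjuno series of linearisation theory. It diverges if $f$ has finitely many critical values and, more generally, if $\nu(r)\le\log_2\log r+O(1)$. It converges if $\nu(r)\ge C\log_2\log r$ for some $C>1$ and all large~$r$.

We say that $f$ has {\it thick loops} if there exist $\delta\in(0,1/2]$ and $C>1$ with the following property. For each large $r$ there is a Jordan curve $\Gamma_r$ in $\{z:r\le|z|\le r^C\}$ which surrounds~$0$, and
\begin{equation}\label{loops}
|f(z)|\ge 4r^C,\qfor z\in D(\zeta,\delta|\zeta|),\ \zeta\in\Gamma_r.
\end{equation}
Our first result is proved in Section~2. None of its hypotheses involves iteration.

\begin{theorem}\label{T1}
Let $f\in\cR\cap M_F$ have thick loops. If $B(f)=\infty$, then every wandering domain of $f$ is a Baker wandering domain.
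\end{theorem}

This applies to some classical functions. Let $P$ be a polynomial with a repelling fixed point $w_0$ of multiplier $\lambda$. Its {\it Poincar\'e function} is the entire solution of $G(\lambda z)=P(G(z))$ with $G(0)=w_0$ and $G'(0)=1$.

\begin{theorem}\label{T2}
Let $G$ be a Poincar\'e function of a quadratic polynomial whose Julia set is disconnected. Then $G$ has infinitely many critical values, but no entire function which is quasiconformally equivalent to $G$ has a wandering domain.
\end{theorem}

The critical values of $G$ can be moved independently within its equivalence class, so this class is infinite-dimensional. As far as we know, these are the first such classes in which Sullivan's theorem has been shown to hold.

Next we consider functions whose critical values are bounded. These never have thick loops. Any number of poles is now allowed.

\begin{theorem}\label{T3}
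Let $f\in\cR$ have a bounded set of critical values. If $f$ has a wandering domain $U$ for which $L(U)$ is totally disconnected, then $B(f)<\infty$.
\end{theorem}

{\it Remark}\quad For entire $f$, the finite points of $L(U)$ lie in the closure of the union of the singular orbits [\ref{BHKMT}]. So the hypothesis on $L(U)$ is automatic if this closure meets $J(f)$ in a totally disconnected set. We have not been able to remove this hypothesis in general. It is used only to exclude an orbit which advances towards $\infty$ in steps much smaller than a cell.

Theorem~\ref{T3} has a converse, which holds for each individual function subject to one further condition:
\begin{itemize}
\item[(R3)] for each $R>0$ there exists $\beta$ such that $|f'(z)|\le|z|^\beta$ for all large $z$ with $|f(z)|\le R$.
\end{itemize}
Let $\cD(f)$ be the set of $g\in\cR$, with bounded critical values, for which there is a quasiconformal map $\psi:\C\to\C$ which takes the critical points of $f$ onto those of $g$, such that
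\[
f(c)=f(c')\quad\Longrightarrow\quad g(\psi(c))=g(\psi(c'))
\]
for critical points $c,c'$ of $f$. Thus the critical values may be moved, but equal critical values must remain equal.

\begin{theorem}\label{T4}
Let $f\in\cR$ have a bounded set of critical values and satisfy {\rm (R3)}. Then the following are equivalent:
\begin{itemize}
\item[(a)] $B(f)<\infty$;
\item[(b)] some $g\in\cD(f)$ has a wandering domain with countable limit set;
\item[(c)] some $g\in\cD(f)$ has a wandering domain with totally disconnected limit set.
\end{itemize}
If {\rm (a)} holds and $\eta>0$, then in {\rm (b)} we can take $|g\circ\psi-f|\le\eta$. In particular, $g$ can be taken to be entire if $f$ is entire.
\end{theorem}

The constructions in [\ref{cB15}] and [\ref{MS20}] use critical points of rapidly increasing multiplicity, whereas in Theorem~\ref{T4} all the critical points are simple. Both sides of the dividing line occur among perturbations of the cosine function.

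\begin{example}\label{ex1}
For each strictly increasing sequence $(n_k)$ of positive integers, there is an entire function $f$ with infinitely many critical values which satisfies the hypotheses of Theorem~\ref{T4}, and for which $B(f)<\infty$ if and only if $\sum 2^{-k}\log n_k<\infty$.
\end{example}

For instance, if $\log n_k\sim 2^k/k^s$, then (b) and (c) hold for this function exactly when $s>1$.

The idea behind Theorems~\ref{T1}--\ref{T3} is as follows. We consider the set of points which follow a wandering orbit for $n$ steps. When the orbit first reaches a new region near $|z|=r$, the logarithm of the conformal radius of this set drops by at least a constant times $2^{-\nu(r)}\log r$, and the total drop must be finite. The use of first arrivals to bound degrees, and the summing of moduli, come from the theory of polynomial puzzles; see Branner and Hubbard [\ref{BH92}]. No puzzle is available here, and its place is taken by a harmonic measure estimate. In Theorem~\ref{T4} we use Bishop's idea [\ref{cB15}] of sending each critical value to the next critical point. Fixed point arguments were used to choose the parameters in such constructions in [\ref{FJL}] and~[\ref{MS20}].

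\section{Proof of Theorem~\ref{T1}}
Throughout this section $f\in\cR$. By (R1), (R2) and the Riemann--Hurwitz formula, each cell $V(z,\eps)$, $\eps\le\eps_0$, is simply connected, and $f$ maps it properly onto $\Delta(f(z),\eps)$ with degree at most~2. The letter $C$ denotes a positive constant which may change from line to line.

\begin{lemma}\label{lift}
Let $\gamma$ be a path in $\C$ which starts at $f(z)$ and has length at most $\ell$ in the metric $|dw|/\la w\ra$. Then $\gamma$ has a lift starting at $z$. If
\[
d=4\eps_0^{-1}(\ell+1)A\la z\ra^{1-\alpha}\le \la z\ra,
\]
then every such lift stays within distance $d$ of $z$.
\end{lemma}
\begin{proof}
Divide $\gamma$ into at most $2\ell/\eps_0+1$ arcs of length at most $\eps_0/2$. An arc which starts at $w$ lies in $\Delta(w,\eps_0)$, so the arcs can be lifted successively inside cells. If $d\le\la z\ra$, then by induction each of these cells has diameter at most $2A\la z\ra^{1-\alpha}$.
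\end{proof}

We need two known results. Part~(a) below was proved by Drach, Pardo-Sim\'on and U\v{c}akar [\ref{DPU}, Theorem~B] and by Ye [\ref{Ye2}], and for entire functions by Prochorov, Rempe and Waterman [\ref{PRW}, Theorem~1.2]. Part~(b) is [\ref{RS08}, Lemma~1].

\begin{lemma}\label{known}
\begin{itemize}
\item[(a)] Every point in a wandering domain of a transcendental meromorphic function has an unbounded orbit.
\item[(b)] For each function in $M_F$ there exists $r_0>0$ such that any Fatou component which contains a Jordan curve surrounding $\{z:|z|\le r_0\}$ is a Baker wandering domain.
\end{itemize}
\end{lemma}

Now let $U$ be a wandering domain of $f$ with the following property: for some $K_0>1$ and all large $r$,
\begin{equation}\label{noann}
\text{no component $U_j$ contains the annulus }\{z:r\le|z|\le K_0r\}.
\end{equation}
Take $z_0\in U$ and put $z_j=f^j(z_0)$. Let $0<\eps\le\eps_0$, take any numbers $e_j\in[\eps,\eps_0]$, and put $\Delta_j=\Delta(z_j,e_j)$.

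Let $W$ be a simply connected domain with $z_n\in W\subset\Delta_n$. We define its {\it pullbacks} $X_n,\ldots,X_0$ by taking $X_n=W$ and, for $j<n$, taking $X_j$ to be the component of $\Delta_j\cap f^{-1}(X_{j+1})$ which contains $z_j$. Then
\begin{equation}\label{incell}
X_j\subset V(z_j,\eps_0),\qfor j<n.
\end{equation}
Each $X_j$ is simply connected, since it is a component of the intersection of two simply connected plane domains.

We write $\Omega_n$ for the domain $X_0$ obtained from $W=\Delta_n$. Thus $\Omega_n$ is the component of $\{z:f^j(z)\in\Delta_j,\ 0\le j\le n\}$ which contains $z_0$. We denote the conformal radius at $z_0$ by $\rad$, and put
\[
\kappa_n=\log\frac{\rad\Omega_n}{\rad\Omega_{n+1}}\ge0.
\]

\begin{lemma}\label{finite}
We have $\sum_{n}\kappa_n<\infty$.
\end{lemma}
\begin{proof}
Fix $a\in J(f)\cap\C$. By \eqref{noann}, for each $j$ and each $z\in U_j$ there is a point $a'\notin U_j$ with $\la z\ra\le|a'-a|\le C\la z\ra$. Comparison with $\C\setminus\{a,a'\}$ shows that the hyperbolic density of $U_j$ at $z$ is at least $1/(C\la z\ra)$. Hence, by the Schwarz--Pick lemma, there is a disc about $z_0$ which is mapped by $f^j$ into $\Delta(z_j,\eps)$ for all $j$. This disc lies in every $\Omega_n$, so $\rad\Omega_n$ is bounded below.
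\end{proof}

The next lemma is our main tool. Put $\mu_0=1$ and
\[
\mu_n=(A+2)\max_{j<n}\la z_j\ra,\qfor n\ge1.
\]

\begin{lemma}\label{key}
Given $\eps$, there exists $\delta_0>0$ such that the following holds, for every choice of the $e_j$, once sufficiently many initial points of the orbit have been discarded and the rest renumbered. Suppose that
\begin{itemize}
\item[(i)] $W$ is as above and has spherical diameter less than $\delta_0$;
\item[(ii)] $X_j\cap W=\emptyset$, for $j<n$;
\item[(iii)] $\Theta:W\to\D$ is a proper analytic map of degree at most $2$, where $\D$ is the unit disc;
\item[(iv)] $Y$ is a simply connected domain with $z_0\in Y\subset X_0$, and $|\Theta\circ f^n|\le e^{-M}$ in $Y$, where $M>0$.
\end{itemize}
Then
\[
\log\frac{\rad X_0}{\rad Y}\ge\frac{M}{16}\,2^{-\nu(\mu_n)}.
\]
\end{lemma}
\begin{proof}
The sets $X_0,\ldots,X_n$ are pairwise disjoint. Indeed, if $X_i$ meets $X_j$, where $i<j$, then on applying $f^{n-j}$ we find that $X_{i+n-j}$ meets $W$, contrary to~(ii).

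First we bound the valence of $f^n$ in $X_0$. By \eqref{incell}, $f$ is at most two-to-one in $X_j$. Since $X_{j+1}$ is simply connected, $f$ is one-to-one in $X_j$ unless $V(z_j,\eps_0)$ contains a critical point $c$ with $f(c)\in X_{j+1}$. If $j\le n-2$, then such a point satisfies $|c|\le\mu_n$ and $|f(c)|\le\mu_n$. Different indices $j$ give different values $f(c)$, by disjointness. Allowing for the index $n-1$ and for $\Theta$, we see that $\Theta\circ f^n$ takes each value at most
\begin{equation}\label{valence}
N=4\cdot2^{\nu(\mu_n)}
\end{equation}
times in $X_0$.

Next we show that little is lost by intersecting with the discs $\Delta_j$. For $j<n$, let $s_j$ be the radius of $\Delta_j$, let $d_j=\dist(z_j,\partial X_j)$, and let $\omega_j$ be the harmonic measure of $\partial X_j\cap\partial\Delta_j$ at $z_j$ in $X_j$. We claim that
\begin{equation}\label{hm}
\omega_j\le C\left(\frac{d_j}{s_j}\right)^{1/2}\frac{\area X_j}{s_j^2},
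\end{equation}
where $C$ is an absolute constant. This is trivial if $d_j\ge s_j/4$. Otherwise, let $l(t)$ be the length of $X_j\cap\partial D(z_j,t)$. For $t\ge d_j$ this circle does not lie in $X_j$, so Tsuji's inequality [\ref{mT59}, Theorem~III.67] gives
\[
\omega_j\le C\exp\left(-\pi\int_{d_j}^{s_j/2}\frac{dt}{l(t)}\right).
\]
The integral over $[d_j,s_j/4]$ is at least $\frac1{2\pi}\log(s_j/(4d_j))$. The integral over $[s_j/4,s_j/2]$ is at least $s_j^2/(16\area X_j)$, by the Cauchy--Schwarz inequality. Since $e^{-x}\le1/x$, we obtain \eqref{hm}.

Now let $\tau\in(0,1)$. We show that we can arrange that
\begin{equation}\label{dj}
d_j\le\min\{\tau,A\la z_j\ra^{-\alpha}\}\,\la z_j\ra,\qfor j<n.
\end{equation}
By \eqref{incell} and (R1), we need only consider those $z_j$ which lie in a fixed disc $D(0,R_\tau)$. After discarding an initial part of the orbit, each of these points is within $\tau/2$ of $J(f)$. The Julia set is perfect and periodic points are dense in it. So there is a finite union $E$ of cycles such that every disc of radius $\tau/2$ with centre in $J(f)\cap D(0,R_\tau+1)$ contains two points of $E$. Let $\delta_0$ be the least spherical distance between points of $E$. If $d_j>\tau$, then $X_j$ contains two points of $E$. Hence so does $W$, since $f$ permutes $E$, and this contradicts~(i). This proves \eqref{dj}.

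Since the $X_j$ are disjoint and $s_j\ge\eps\la z_j\ra$, it follows from \eqref{hm} and \eqref{dj} that
\[
\sum_{j<n}\omega_j\le C\eps^{-5/2}\iint_{\C}\frac{\min\{\tau,2A\la z\ra^{-\alpha}\}^{1/2}}{\la z\ra^2}\,dx\,dy.
\]
By dominated convergence, we can fix $\tau$ so that the right-hand side is at most~$1/2$.

Let $h:\D\to X_0$ be a Riemann map with $h(0)=z_0$. The bounded functions $f^j\circ h$, $0\le j\le n$, have radial limits almost everywhere, and $\partial X_j\subset\partial\Delta_j\cup f^{-1}(\partial X_{j+1})$. So along almost every radius, either $f^n\circ h$ tends to $\partial W$, or $f^j\circ h$ tends to $\partial\Delta_j$ for some $j<n$. By L\"owner's lemma, the proportion of radii along which $f^j\circ h$ tends to $\partial\Delta_j$ is at most $\omega_j$. Hence the function $H=\Theta\circ f^n\circ h$ satisfies $|H(te^{i\theta})|\to1$ as $t\to1$, for a set of $\theta$ of measure at least~$\pi$.

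Finally we use a length--area argument. Put $Y'=h^{-1}(Y)$ and
\[
S=\{\zeta\in\D:|H(\zeta)|>e^{-M}\}\subset\D\setminus Y'.
\]
On each of the radii just found, the integral of $|H'/H|$ over the part in $S$ is at least $M$. Therefore
\begin{equation}\label{LA}
(\pi M)^2\le\iint_S\left|\frac{H'}{H}\right|^2t\,dt\,d\theta\ \iint_{\D\setminus Y'}\frac{dt\,d\theta}{t}.
\end{equation}
The first factor is at most $2\pi MN$, by \eqref{valence}. The second is at most $2\pi\log(\rad X_0/\rad Y)$. This follows by letting $t\to0$ in the classical fact that the modulus of the ring domain $Y'\setminus\overline{D(0,t)}$ is at most $(2\pi)^{-2}$ times its logarithmic area. Thus \eqref{LA} gives $\log(\rad X_0/\rad Y)\ge M/(4N)$, as required.
\end{proof}

From now on we assume that the orbit has been renumbered as in Lemma~\ref{key}. We call $n\ge1$ a {\it jump} if
\[
|z_n-z_j|\ge|z_n|^{1-\alpha/2},\qfor j<n.
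\]
Put $\rho_k=\exp(2^k)$ and let $p\ge1$. We say that $k$ is {\it $p$-good} if there is a jump $n$ with $|z_n|\ge\rho_k$ and $\mu_n\le\rho_k^p$. Since $\nu$ is non-decreasing, it follows from \eqref{B} that
\begin{equation}\label{test}
\sum_{k=1}^\infty2^{k}\,2^{-\nu(\rho_k^p)}<\infty\quad\Longrightarrow\quad B(f)<\infty.
\end{equation}

\begin{lemma}\label{jumps}
The sum of $2^{k}\,2^{-\nu(\rho_k^p)}$ over all $p$-good $k$ is finite.
\end{lemma}
\begin{proof}
Let $n$ be a jump with $|z_n|$ large, and let $W=D(z_n,\frac12|z_n|^{1-\alpha/2})$. Then $W\subset\Delta_n$ and (i) holds. If $X_j$ meets $W$, where $j<n$, then by \eqref{incell}
\[
|z_j-z_n|\le\tfrac12|z_n|^{1-\alpha/2}+A\la z_j\ra^{1-\alpha}.
\]
This forces $|z_j|\le2|z_n|$, and then contradicts the definition of a jump. So (ii) holds.

Let $\Theta:W\to\D$ be affine and let $Y=\Omega_{n+1}$. Since $f^n(Y)\subset V(z_n,\eps_0)\subset W$, we have $\Omega_{n+1}\subset X_0\subset\Omega_n$. By (R1), condition (iv) holds with $M=\frac{\alpha}{3}\log|z_n|$. Hence
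\[
\kappa_n\ge\frac{\alpha}{48}\,2^{-\nu(\mu_n)}\log|z_n|.
\]
The sum of $2^k\,2^{-\nu(\rho_k^p)}$ over those $k$ for which $\rho_k\le|z_n|$ and $\mu_n\le\rho_k^p$ is at most $2\cdot2^{-\nu(\mu_n)}\log|z_n|\le96\kappa_n/\alpha$. The result now follows from Lemma~\ref{finite}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
If $f\in M_F$ and $U$ is a wandering domain which is not a Baker wandering domain, then \eqref{noann} holds, by Lemma~\ref{known}(b). So it is sufficient to prove that
\begin{equation}\label{claim}
\text{if $f\in\cR$ has thick loops and $U$ satisfies \eqref{noann}, then $B(f)<\infty$.}
\end{equation}
Take $e_j=\eps=\eps_0$, and let $\delta$ and $C$ be as in \eqref{loops}. Let $r$ be large. By Lemma~\ref{known}(a), there is a least $n$ such that $z_n$ does not lie inside $\Gamma_r$. Then $n\ge1$, $|z_n|\ge r$, and $|z_j|\le r^C$ for $j<n$.

If $|z_n|\ge2r^C$, then $|z_n-z_j|\ge|z_n|/2$ for $j<n$. Suppose that $|z_n|<2r^C$. For $j<n$, the segment $[z_j,z_n]$ meets $\Gamma_r$ at a point $\zeta$. Since $|f(z_j)|<4r^C$, we have $|z_j-\zeta|\ge\delta|\zeta|$, by \eqref{loops}. So
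\[
|z_j-z_n|\ge\delta|\zeta|+|\zeta-z_n|\ge\delta|z_n|.
\]
In both cases $n$ is a jump. Taking $r=\rho_k$, we see that all large $k$ are $(C+1)$-good. Thus $B(f)<\infty$, by Lemma~\ref{jumps} and \eqref{test}.
\end{proof}

\section{Proofs of Theorems~\ref{T2} and~\ref{T3}}
We use the following standard estimates; see [\ref{AIM}, Chapter~3]. If $\psi:\C\to\C$ is $K$-quasiconformal and fixes $0$ and $1$, then
\begin{equation}\label{Q1}
C^{-1}|z|^{1/K}\le|\psi(z)|\le C|z|^K,\qfor|z|\ge1,
\end{equation}
and
\begin{equation}\label{Q2}
C^{-1}\left|\frac{z'-z}{z}\right|^{K}\le\left|\frac{\psi(z')-\psi(z)}{\psi(z)}\right|\le C\left|\frac{z'-z}{z}\right|^{1/K},\qfor 0<|z'-z|\le|z|,
\end{equation}
where $C$ depends only on $K$. Without the normalisation, these estimates hold for large $z$ with $C$ depending on $\psi$. In particular, if a family of sets satisfies a bound of the form (R1), then so do their images under $\psi$.

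\begin{proof}[Proof of Theorem~\ref{T2}]
Let $P$ be the quadratic polynomial. We may assume that its critical point is $0$. The points $P^k(0)$, $k\ge1$, are distinct, and $2^{-k}\log|P^k(0)|$ has a positive limit.

First we show that $G\in\cR$. Take $\eps_0$ so small that each disc $\Delta(a,\eps_0)$ contains at most one of the points $P^k(0)$. Let $w$ lie in a fixed compact set, and let $Y$ be the component of $P^{-n}(\Delta(P^n(w),\eps_0))$ which contains $w$. The map $P^n$ has only simple critical points, and its restriction to $Y$ has at most one critical value. So $Y$ contains at most one critical point of $P^n$.

The polynomial $P$ is hyperbolic, so it is uniformly expanding in a suitable metric on a neighbourhood of $J(P)$. It is also uniformly expanding near $\infty$ in the metric $|dw|/\la w\ra$. The orbit $w,\ldots,P^n(w)$ consists of a stretch near $J(P)$, then a stretch of bounded length, and then a stretch near $\infty$; any of these may be empty. If $\eps_0$ is small, then pullbacks shrink exponentially along the first and last stretches. Along the middle stretch, a small diameter grows to at most a constant times its square root. Hence $\diam Y\le C\theta^n$, for some $\theta<1$.

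Choose $t>0$ such that $G$ is univalent in $D(0,2t)$, and fix a large $n_0$. Given $z$, write $z=\lambda^n\zeta$, where $n\ge n_0$ is least such that $|\zeta|\le t$, and take $w=G(\zeta)$ above. Then $\overline Y\subset G(D(0,2t))$. Since $G(\lambda^n\,\cdot)=P^n\circ G$, the cell of $G$ at $z$ is $\lambda^n(G|_{D(0,2t)})^{-1}(Y)$. It contains at most one critical point, counted with multiplicity, and has diameter at most $C|\lambda|^n\theta^n$. As $|\lambda|^n$ is comparable with $\la z\ra$, we obtain $G\in\cR$.

This argument also shows that every critical value of $G$ is one of the $P^k(0)$. Conversely, $G$ has a zero $z^*$, by Lemma~\ref{lift}, and $\lambda^kz^*$ is then a critical point with value $P^k(0)$. So $G$ has infinitely many critical values.

Now let $g=\phi\circ G\circ\psi^{-1}$ be entire, where $\phi$ and $\psi$ are quasiconformal. By \eqref{Q2}, there exists $\eps_1>0$ such that $\phi^{-1}(\Delta(\phi(a),\eps_1))\subset\Delta(a,\eps_0)$ for all $a$. So the $\eps_1$-cells of $g$ lie in the images under $\psi$ of the $\eps_0$-cells of $G$, and hence $g\in\cR$. The critical values of $g$ are the points $\phi(P^k(0))$. By \eqref{Q1}, the radii $r_k$ for $g$ satisfy $\log r_k\ge2^k/C$, so $B(g)=\infty$.

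The use of loops on which a Poincar\'e function is large goes back to Mihaljevi\'c-Brandt and Peter [\ref{MP12}]. Since $J(P)$ is totally disconnected, there is a Jordan curve $\gamma$ in $D(0,t)$ which surrounds $0$, and a compact neighbourhood $N$ of $\gamma$, such that $G(N)\cap J(P)=\emptyset$. For large $n$ we then have $\log|G|\ge2^n/C$ on $\lambda^nN$, and hence $\log|g|\ge2^n/C$ on $\psi(\lambda^nN)$. On the curve $\psi(\lambda^n\gamma)$ we have $n/C\le\log|\zeta|\le Cn$, by \eqref{Q1}. By \eqref{Q2}, there exists $\delta>0$, independent of $n$, such that $D(\zeta,\delta|\zeta|)\subset\psi(\lambda^nN)$ for all $\zeta$ on this curve. Thus $g$ has thick loops.

Finally, choose $\zeta_0\ne0$ with $G(\zeta_0)\in J(P)$. Then $g$ is bounded at the points $x_n=\psi(\lambda^n\zeta_0)$. These points tend to $\infty$, and $|x_{n+1}/x_n|$ is bounded, by \eqref{Q2}. By lifting a segment from $g(x_n)$ to a fixed point of the set $J(g)$, we deduce from Lemma~\ref{lift} that $\dist(x_n,J(g))=o(|x_n|)$. So every wandering domain of $g$ would satisfy \eqref{noann}. By \eqref{claim}, there are none.
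\end{proof}

For the rest of the paper, $f\in\cR$ has all its critical values in $D(0,R/2)$, where $R\ge10$. Then $f$ is a covering map over $\{w:R<|w|<\infty\}$.

\begin{lemma}\label{circles}
Let $b\in\C$. For each large $r$ there is a point $x$ such that $f(x)=b$ and $r/2\le|x|\le2r$.
\end{lemma}
\begin{proof}
A covering of a punctured disc is either universal or of finite degree. In the second case the corresponding component of $\{z:R<|f(z)|<\infty\}$ is punctured at a pole, since $f$ is transcendental. So every component of $\{z:R<|f(z)|\le\infty\}$ is simply connected. It follows that each large circle $|z|=r$ contains a point $x'$ with $|f(x')|\le R$. Now apply Lemma~\ref{lift} to the segment from $f(x')$ to $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
By Lemma~\ref{circles}, with $b\in J(f)$, the domain $U$ satisfies \eqref{noann}. We show that if $k$ is not $2$-good, then $\nu(\rho_k^2)$ is very large.

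Increase $R$ so that $V(z,\eps_0)\subset\Delta(z,\eps_0/3)$ for $|z|>R$. Then, for $|z|>R$ and $0<t\le\eps_0$, we have
\begin{equation}\label{contr}
V(z,t)\subset\Delta(z,\sqrt t\,),\qquad\text{and}\qquad V(z,t)\subset\Delta(z,t/3)\quad\text{if }|f(z)|>R.
\end{equation}
The second inclusion follows from the Schwarz lemma, applied to the inverse of $f$ in $V(z,\eps_0)$. For the first, use a Riemann map of $V(z,\eps_0)$ to represent $f$ as a Blaschke product $\beta$ of degree at most 2 with $\beta(0)=0$. The component of $\{\zeta:|\beta(\zeta)|<t/\eps_0\}$ containing $0$ lies in $D(0,3\sqrt{t/\eps_0}\,)$, and we apply the Schwarz lemma again.

Since $L(U)$ is compact and totally disconnected, it can be covered by open sets $N_0,\ldots,N_s$ in $\hat{\C}$ with disjoint closures, such that
\[
N_0\subset\{z:|z|>R\}\cup\{\infty\}\quad\text{and}\quad N_i\subset D(a_i,\eps_0/8),\qfor i\ge1,
\]
for some $a_i\in\C$. Put $Q_i=D(a_i,\eps_0/4)$. Choose $\eps'\in(0,\eps_0/3)$ so small that
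\begin{equation}\label{sep}
\Delta(z,3\eps')\cap\Delta(z',3\eps')=\emptyset\quad\text{if $z$ and $z'$ lie in different sets $N_i$,}
\end{equation}
and $\Delta(z,3\eps')\subset Q_i$ for $z\in N_i$, $i\ge1$. Put $\eps=\eps'^2/3$. We discard enough of the orbit to ensure that Lemma~\ref{key} applies and that each $z_j$ lies in some $N_i$. We call $i$ the {\it colour} of $j$. We take $e_j=\eps'$ if $j$ has colour $0$, and $e_j=\eps$ otherwise. Let $T=\sum\kappa_n$, which is finite by Lemma~\ref{finite}.

Suppose that $n<m$ and that $n,\ldots,m-1$ all have colour $0$. For $n\le j\le m$, let $W_j$ be the component of $f^{-(m-j)}(\Delta(z_m,3e_m))$ which contains $z_j$. By \eqref{contr},
\begin{equation}\label{Wj}
W_j\subset\Delta(z_j,3^{j+1-m}\eps')\subset\Delta_j,\qfor n\le j<m,
\end{equation}
and $f^{m-n}:W_n\to W_m$ is proper of degree at most 2. Note that $f^n(\Omega_m)\subset W_n$, and that the domains $\Omega_m$ contain a fixed disc. So \eqref{Wj} shows that the colours cannot all be $0$ from some point on.

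Let $X_j$ be the pullbacks of $W=W_n$. We call the pair $(n,m)$ {\it admissible} if $W_n$ satisfies (i) and (ii) of Lemma~\ref{key}. We have $\Omega_m\subset X_0\subset\Omega_{m-1}$. So we can apply Lemma~\ref{key} with $Y=\Omega_m$, $M=\log3$, and $\Theta$ equal to $f^{m-n}$ followed by an affine map. This gives
\begin{equation}\label{adm}
\kappa_{m-1}\ge\tfrac1{16}\,2^{-\nu(\mu_n)},\quad\text{if $(n,m)$ is admissible.}
\end{equation}

To verify (ii) we use the following observation. Suppose that $X_j$ meets $W_n$, where $j<n$. Then, for $0\le t\le m-n$, the set $f^t(X_j)$ lies in $\Delta_{j+t}$, by \eqref{Wj}, and meets $W_{n+t}$. So, by \eqref{sep},
\begin{equation}\label{same}
j+t\text{ and }n+t\text{ have the same colour,}\qfor0\le t\le m-n.
\end{equation}
This gives two sources of admissible pairs.

First, let $n,\ldots,n+\ell$ be the earliest run of $\ell+1$ consecutive times of colour $0$. Then (ii) holds for $(n,n+\ell)$, by \eqref{same}. Also, (i) holds if $\ell$ is at least some constant $\ell_0$, by \eqref{Wj}. Different values of $\ell$ give different values of $n+\ell$.

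Second, for $n$ of colour $0$, let $m(n)$ be the first later time which has a colour $i\ne0$. Put $\ell=m(n)-n$, and let $Z$ be the component of $f^{-\ell}(Q_i)$ which contains $z_n$. We call $(\ell,i,Z)$ the {\it label} of $n$. Since $Q_i\subset\Delta(z_{m(n)},\eps_0)$, it follows by induction that
\begin{equation}\label{Z}
Z\subset V(z_n,\eps_0).
\end{equation}
If (ii) fails for $(n,m(n))$ at the index $j$, then \eqref{same} shows that $j$ has colour $0$, and that $m(j)=j+\ell$ has colour $i$. Moreover, $X_j\cup W_n$ is connected and is mapped by $f^\ell$ into $Q_i$. So $j$ has the same label as $n$. Thus $(n,m(n))$ is admissible whenever $|z_n|$ is large and $n$ is the first time at which its label occurs.

Now suppose that $k$ is large and is not $2$-good. Write $\rho=\rho_k$ and $N=2^{\nu(\rho^2)}$. By Lemma~\ref{known}(a), there is a first time $n^*$ with $|z_{n^*}|>2\rho$. We have $\mu_n\le\rho^2$ for $n\le n^*$. So, by \eqref{adm}, admissible pairs $(n,m)$ with $n\le n^*$ involve at most $16TN$ values of $m$. In particular, by the first source of admissible pairs, every run of times of colour $0$ before $n^*$ has length at most $\ell_0+16TN$.

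For $t\in[\frac54\rho,\frac32\rho]$, the first time $n$ with $|z_n|>t$ is not a jump, since $k$ is not $2$-good. Hence $|z_n|<t+|z_n|^{1-\alpha/2}$, so $|z_n|<t+3\rho^{1-\alpha/2}$. Taking values of $t$ at intervals of $4\rho^{1-\alpha/2}$, we obtain at least $\rho^{\alpha/2}/16$ times $n<n^*$ for which the moduli $|z_n|$ lie in $[\frac54\rho,\frac74\rho]$ and differ pairwise by at least $\rho^{1-\alpha/2}$.

By \eqref{Z} and (R1), these times have different labels. The first occurrence $n'$ of each of these labels satisfies $n'<n^*$ and $|z_{n'}|>\rho$, so $(n',m(n'))$ is admissible. Those $n'$ which have the same value of $m(n')$ lie in a single run of colour $0$. Therefore
\[
\rho^{\alpha/2}/16\le16TN(\ell_0+16TN).
\]
Thus $2^{-\nu(\rho_k^2)}\le C\rho_k^{-\alpha/4}$ for all large $k$ which are not $2$-good. So the sum of $2^k\,2^{-\nu(\rho_k^2)}$ over these $k$ is finite. Together with Lemma~\ref{jumps} and \eqref{test}, this gives $B(f)<\infty$.
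\end{proof}

\section{Proof of Theorem~\ref{T4}}
We begin with a standard surgery which moves critical values. Fix $\eta$ with $0<\eta\le\eps_0/100$.

\begin{lemma}\label{surgery}
Suppose that a number $w(c)$, with $|w(c)|\le\eta$, is given for each critical point $c$ of $f$. Then there exist a $2$-quasiconformal map $\psi$, which fixes $0$ and $1$, and a function $g\in\cR$, such that:
\begin{itemize}
\item[(a)] $|g\circ\psi-f|\le\eta$, and $g\circ\psi=f$ wherever $|f|\ge3R/4$;
\item[(b)] the critical points of $g$ are the points $\psi(c)$, and $g(\psi(c))=f(c)+w(c)$;
\item[(c)] $\psi$ depends continuously on $w$, with respect to the product topology and locally uniform convergence;
\item[(d)] if $w(c)=0$ for $|c|\le r$, then $\psi$ tends locally uniformly to the identity as $r\to\infty$, uniformly in $w$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $V_c$ be the component of $f^{-1}(D(f(c),\eps_0/4))$ which contains $c$. If $z\in V_c$, then $V_c\subset V(z,\eps_0)$. So the sets $V_c$ are disjoint, by (R2), and they form a locally finite family, by (R1).

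Let $\chi:\C\to[0,1]$ be smooth and supported in $D(0,\eps_0/4)$, with $\chi(0)=1$ and $|\nabla\chi|\le16/\eps_0$. Put $h=f+w(c)\chi(f-f(c))$ in $V_c$, and $h=f$ elsewhere. In $V_c$, the map $h$ is $f$ followed by a $2$-quasiconformal diffeomorphism. By the measurable Riemann mapping theorem, $h=g\circ\psi$, where $\psi$ is $2$-quasiconformal and fixes $0$ and $1$, and $g$ is meromorphic.

Parts (a) and (b) are clear. Parts (c) and (d) hold because pointwise convergence of the Beltrami coefficients implies locally uniform convergence of the normalised solutions. By (a), each $(\eps_0/4)$-cell of $g$ lies in the image under $\psi$ of an $\eps_0$-cell of $f$, so $g\in\cR$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Clearly (b) implies (c). If (c) holds, then $B(g)<\infty$, by Theorem~\ref{T3}. By \eqref{Q1} and the definition of $\cD(f)$, the counting functions of $g$ and $f$ satisfy $\nu_g(r)\le\nu_f(r^C)$ for large $r$. So $B(f)<\infty$, by \eqref{B}.

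Now suppose that $B(f)<\infty$. List the distinct critical values of $f$ as $v_1,v_2,\ldots$, and let $c_k$ be a critical point of least modulus with $f(c_k)=v_k$. We order them so that $|c_k|$ is non-decreasing. Then
\begin{equation}\label{ck}
\sum_k2^{-k}\log^+|c_k|<\infty.
\end{equation}
We shall move each $v_k$, for $k$ large, to a point whose orbit reaches the next critical point with only polynomial expansion on the way.

{\it Step 1: ladders.}\quad Put $b=e^2R$. If $R<|f(x)|<\infty$ and a value of $\log f(x)$ is chosen, then there is an analytic function $\Phi_x$ in $\{\zeta:\Re\zeta>\log R\}$ such that
\[
f\circ\Phi_x=\exp\quad\text{and}\quad\Phi_x(\log f(x))=x.
\]
It is univalent in each disc of radius 1, so $|\Phi_x''/\Phi_x'|\le4$ for $\Re\zeta\ge\log R+1$. When $f(x)=b$, we use the real logarithm.

Let $\psi$ and $g$ be as in Lemma~\ref{surgery}. For $|z|\ge1$, let $\Lambda(z)$ be the value of $\log\psi(z)$ obtained from $\log\psi(1)=0$ by continuation anticlockwise along the unit circle and then along a ray. It depends continuously on $w$. We write $\log z$ for its value when $\psi$ is the identity. By \eqref{Q1} and \eqref{Q2},
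\begin{equation}\label{Lam}
|\Lambda(z)|\le C(1+\log|z|)\quad\text{and}\quad\Re\Lambda(z)\ge\tfrac12\log|z|-C,
\end{equation}
where $C$ is an absolute constant.

Let $\rho^*$ be a large constant. A {\it ladder} with base $\rho\ge\rho^*$ is a sequence $x_0,x_1,\ldots$ such that
\[
f(x_i)=b\quad\text{and}\quad\tfrac12\rho^{2^i}\le|x_i|\le2\rho^{2^i}.
\]
Ladders exist for every such base, by Lemma~\ref{circles}. By \eqref{Lam}, there is an absolute constant $C_1$ such that, if $\rho^*$ is large, then the convex set
\[
H_i=\{\zeta:\Re\zeta>\log b,\ |\zeta|<C_1\log|x_i|\}
\]
contains $D(\Lambda(z),2)$ whenever $\rho/2\le|z|\le\rho^{2^{i+2}}$. By Lemma~\ref{lift}, the set $\Phi_{x_i}(H_i)$ lies within $O(|x_i|^{1-\alpha}\log|x_i|)$ of $x_i$. So, by \eqref{Q2}, if $\rho^*$ is large, then there is a branch $T_i$ of $\log(\psi\circ\Phi_{x_i})$ such that
\begin{equation}\label{Ti}
T_i(H_i)\subset D(\Lambda(x_i),1/4)\quad\text{and}\quad g(e^{T_i(\zeta)})=e^\zeta.
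\end{equation}
The second identity shows that $T_i$ is analytic, and univalent in each disc of radius 1 in $H_i$.

We now fix $\rho^*$. Replacing $f(z)$ by $f(tz)$, where $t\ge1$, replaces $A$ by $At^{-\alpha}$. It does not affect $\cD(f)$, our hypotheses, or the validity of the choice of $\rho^*$. So we may assume that $A$ is as small as we wish.

{\it Step 2: entering a ladder.}\quad Take finitely many points of $D(0,R/2)$, none of them a pole, such that every $v_k$ is within $\eta/4$ of one of them. For each such point $a'$, choose a ladder with base $\max\{\rho^*,|f(a')|\}$. Its first point $x_0$ can be joined to $f(a')$ by a path of length at most $3\rho^*$ in the metric of Lemma~\ref{lift}. If $A$ is small enough, then that lemma gives a point $a$ such that
\begin{equation}\label{entry}
f(a)=x_0,\quad|a-a'|\le\eta/4\quad\text{and}\quad\Phi_a(D(\log x_0,1))\subset D(a,\eta/4).
\end{equation}
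To each $k$ we assign one of these finitely many points $a$, with $|a-v_k|\le\eta/2$, together with its ladder.

{\it Step 3: choosing the critical values.}\quad Let $k_0$ be large, and let $\mathcal W$ be the set of sequences $(w_k)_{k\ge k_0}$ with $|w_k|\le\eta$. It is convex, and compact in the product topology. Given such a sequence, apply Lemma~\ref{surgery} with $w(c)=w_k$ if $f(c)=v_k$ and $k\ge k_0$, and with $w(c)=0$ otherwise. Then $g\in\cD(f)$. Since $w(c)=0$ for $|c|<|c_{k_0}|$, we can take $k_0$ so large that
\begin{equation}\label{near}
|\psi(z)-z|\le\eta/4,\qfor|z|\le R,\quad\text{and}\quad|\Lambda(x_0)-\log x_0|\le1/4,
\end{equation}
for all sequences in $\mathcal W$ and each of our ladders. We also require that $|c_{k_0}|\ge\rho^2$ for the base $\rho$ of each of these ladders.

Fix $k\ge k_0$, with its point $a$ and ladder $(x_i)$. Let $q\ge0$ satisfy $\rho^{2^{q+1}}\le|c_{k+1}|<\rho^{2^{q+2}}$, and define
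\[
\zeta_{q+1}=\Lambda(c_{k+1}),\qquad\zeta_i=T_i(\zeta_{i+1})\quad(0\le i\le q),\qquad y_k=\psi(\Phi_a(\zeta_0)).
\]
These points are well defined, by \eqref{Ti}. Also, $|\zeta_0-\log x_0|\le1/2$, so $|y_k-v_k|\le\eta$, by \eqref{entry} and \eqref{near}. Thus $(w_k)\mapsto(y_k-v_k)$ is a continuous map of $\mathcal W$ into itself. It has a fixed point, by the Schauder--Tychonoff theorem.

Let $\psi$ and $g$ correspond to this fixed point, and put $p_k=\psi(c_k)$. Under $g$ we have
\begin{equation}\label{orbit}
p_k\mapsto y_k\mapsto e^{\zeta_0}\mapsto\cdots\mapsto e^{\zeta_{q+1}}=p_{k+1},\qfor k\ge k_0.
\end{equation}

{\it Step 4: the wandering domain.}\quad From now on, constants may depend on $f$ and $g$, but not on $k$ or $i$. By (R3), we have $|\Phi_{x_i}'(\log b)|\ge|x_i|^{-C}$. The bound on $\Phi_{x_i}''/\Phi_{x_i}'$ then gives $|\Phi_{x_i}'|\ge|x_i|^{-C}$ throughout $H_i$. By Koebe's theorem and \eqref{Q2}, the set $T_i(D(\zeta_{i+1},1))$ contains $D(\zeta_i,|x_i|^{-C})$. So $|T_i'(\zeta_{i+1})|\ge|x_i|^{-C}$.

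Now $\prod_{i\le q}|x_i|\le|c_{k+1}|^C$, and only finitely many maps $\psi\circ\Phi_a$ occur. Hence the univalent map
\[
\psi\circ\Phi_a\circ T_0\circ\cdots\circ T_q\circ\log,
\]
which is a branch of $g^{-(q+2)}$ in $D(p_{k+1},1)$ when $\log p_{k+1}$ is taken to be $\zeta_{q+1}$, has derivative of modulus at least $|c_{k+1}|^{-C}$ at $p_{k+1}$. By Koebe's theorem and the Schwarz lemma,
\[
|g^{q+2}(z)-p_{k+1}|\le|c_{k+1}|^C|z-y_k|,\qfor|z-y_k|<|c_{k+1}|^{-C}.
\]

Next, (R3) shows that $|f|<3R/4$ in $D(c_k,|c_k|^{-C})$. So, by \eqref{Q2}, we have $|g|<R$ in a disc $D(p_k,|c_k|^{-C})$. Since $g'(p_k)=0$, it follows that $|g(z)-y_k|\le2R|c_k|^{2C}|z-p_k|^2$ in this disc. Combining these estimates, we obtain
\begin{equation}\label{quad}
|g^{q+3}(z)-p_{k+1}|\le N_k|z-p_k|^2,\qfor|z-p_k|<1/N_k,
\end{equation}
where $N_k=|c_{k+1}|^C$ for a suitable $C$.

By \eqref{ck}, we can define $\sigma_k>0$ by
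\[
\log\frac1{\sigma_k}=\sum_{j\ge k}2^{k-j}\log N_j.
\]
Then $\sigma_k\le1/N_k$ and $N_k^2\sigma_k^2=\sigma_{k+1}$. So $g^{q+3}$ maps $D(p_k,\sigma_k)$ into $D(p_{k+1},\sigma_{k+1})$, by \eqref{quad}. The first image of $D(p_k,\sigma_k)$ lies in $D(0,R)$, and the other intermediate images lie in $\{z:|z|>b\}$. Hence $p_{k_0}\in F(g)$, by Montel's theorem.

It remains to find the accumulation points of the orbit \eqref{orbit}. By \eqref{Ti} and Cauchy's estimate, $|T_i'|\le1/3$ in $D(\Lambda(x_{i+1}),1/4)$. So, as $k\to\infty$ through the indices assigned to a given point $a$, each $\zeta_i$ with $i$ fixed converges, and hence so does $y_k$. Also, $p_k\to\infty$, and $e^{\zeta_i}\to\infty$ as $i\to\infty$, uniformly in $k$. Thus the set of accumulation points is countably infinite and contains $\infty$.

In an eventually periodic Fatou component, an orbit either has finitely many accumulation points or eventually lies in a compact subset of a rotation domain; see [\ref{wB93}, Theorem~6]. So $p_{k_0}$ lies in a wandering domain of $g$, and its limit set is countable. This proves (b). The last assertion of the theorem follows from Lemma~\ref{surgery}(a), once the rescaling in Step~1 has been absorbed into $\psi$.
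\end{proof}

\section{An example}
\begin{proof}[Proof of Example~\ref{ex1}]
Apply Lemma~\ref{surgery} to $\cos z$, with $w(2\pi n_k)=\eta/k$ for $k\ge1$, and with $w(c)=0$ at all the other critical points. We obtain an entire function $f\in\cR$ and a quasiconformal map $\psi$ such that $|f\circ\psi-\cos|\le\eta$. The critical values of $f$ are $\pm1$ and $1+\eta/k$, $k\ge1$. The only critical point with value $1+\eta/k$ is $\psi(2\pi n_k)$. By \eqref{Q1}, for large $r$ we have
\[
\#\{k:n_k\le r^{1/3}\}\le\nu(r)\le2+\#\{k:n_k\le r^{3}\}.
\]
So, by \eqref{B}, $B(f)<\infty$ if and only if $\sum2^{-k}\log n_k<\infty$.

To check (R3), suppose that $z$ is large and $|f(z)|\le R'$. Then $|\cos|$ is bounded in $D(\psi^{-1}(z),1)$ by a constant which depends only on $R'$. By \eqref{Q1} and \eqref{Q2}, the same is true of $|f|$ in a disc $D(z,|z|^{-C})$. Condition (R3) now follows from Cauchy's estimate.
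\end{proof}

\section{References}
\begin{enumerate}

\item\label{AIM} K. Astala, T. Iwaniec and G. Martin, {\it Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\item\label{iB76} I.N. Baker, An entire function which has wandering domains, {\it J. Austral. Math. Soc. Ser. A}, 22 (1976), 173--176.

\item\label{BKL} I.N. Baker, J. Kotus and Y. L\"u, Iterates of meromorphic functions IV: Critically finite functions, {\it Results Math.}, 22 (1992), 651--656.

\item\label{wB93} W. Bergweiler, Iteration of meromorphic functions, {\it Bull. Amer. Math. Soc.}, 29 (1993), 151--188.

\item\label{BHKMT} W. Bergweiler, M. Haruta, H. Kriete, H.-G. Meier and N. Terglane, On the limit functions of iterates in wandering domains, {\it Ann. Acad. Sci. Fenn. Ser. A I Math.}, 18 (1993), 369--375.

\item\label{cB15} C.J. Bishop, Constructing entire functions by quasiconformal folding, {\it Acta Math.}, 214 (2015), 1--60.

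\item\label{BH92} B. Branner and J.H. Hubbard, The iteration of cubic polynomials, Part II: Patterns and parapatterns, {\it Acta Math.}, 169 (1992), 229--325.

\item\label{DPU} K. Drach, L. Pardo-Sim\'on and B. U\v{c}akar, Bounded-orbit wandering domains do not exist, arXiv:2609.30103.

\item\label{EL92} A. Eremenko and M. Lyubich, Dynamical properties of some classes of entire functions, {\it Ann. Inst. Fourier}, 42 (1992), 989--1020.

\item\label{FJL} N. Fagella, X. Jarque and K. Lazebnik, Univalent wandering domains in the Eremenko--Lyubich class, {\it J. Anal. Math.}, 139 (2019), 369--395.

\item\label{GK86} L.R. Goldberg and L. Keen, A finiteness theorem for a dynamical class of entire functions, {\it Ergodic Theory Dynam. Systems}, 6 (1986), 183--192.

\item\label{MS20} D. Mart\'{\i}-Pete and M. Shishikura, Wandering domains for entire functions of finite order in the Eremenko--Lyubich class, {\it Proc. London Math. Soc.}, 120 (2020), 155--191.

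\item\label{MP12} H. Mihaljevi\'c-Brandt and J. Peter, Poincar\'e functions with spiders' webs, {\it Proc. Amer. Math. Soc.}, 140 (2012), 3193--3205.

\item\label{MR13} H. Mihaljevi\'c-Brandt and L. Rempe-Gillen, Absence of wandering domains for some real entire functions with bounded singular sets, {\it Math. Ann.}, 357 (2013), 1577--1604.

\item\label{PRW} N. Prochorov, L. Rempe and J. Waterman, Absence of bounded-orbit wandering domains, arXiv:2609.28279.

\item\label{RS08} P.J. Rippon and G.M. Stallard, On multiply connected wandering domains of meromorphic functions, {\it J. London Math. Soc.}, 77 (2008), 405--423.

\item\label{dS85} D. Sullivan, Quasiconformal homeomorphisms and dynamics I: Solution of the Fatou--Julia problem on wandering domains, {\it Ann. of Math.}, 122 (1985), 401--418.

\item\label{mT59} M. Tsuji, {\it Potential theory in modern function theory}, Maruzen, 1959.

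\item\label{Ye1} Z. Ye, Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems, arXiv:2609.23834.

\item\label{Ye2} Z. Ye, Hyperbolic area methods in meromorphic dynamics and elliptic polynomial skew products, arXiv:2609.30067.

\end{enumerate}

\end{document}
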